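\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist{itemsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bx}{\bm{x}}
\newcommand{\bz}{\bm{z}}
\newcommand{\mRMSE}{\mathsf{mRMSE}}
\newcommand{\depth}{\mathsf{depth}}
\newcommand{\lca}{\mathsf{lca}}
\newcommand{\hull}{\mathsf{hull}}
\newcommand{\twr}{\mathsf{twr}}
\newcommand{\run}{\mathsf{run}}
\newcommand{\Noise}{\mathsf{Noise}}

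\title{On the Optimal Error of Differentially Private Counting on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider releasing all subtree counts of a depth-$d$ tree under $(\eps,\delta)$-differential privacy when a multiplicative error $\alpha$ is allowed. Ghazi, Kamath, Kumar, Manurangsi and Wu achieved additive error $O(\alpha^{-3}\eps^{-1}\log(d/\delta))$, and the best dependence on the depth obtained since is $\log\log d$. We reduce this dependence to $\log^* d$ and replace the factor $\alpha^{-3}$ by an additive term polylogarithmic in $1/\alpha$. Under mild conditions on $\delta$ and $d$, we prove a lower bound that matches in all four parameters up to a constant factor.
\end{abstract}

\section{Introduction}

Differential privacy (DP) \cite{DMNS06,DKMMN06} limits how much a published statistic can depend on any one person's record. We describe a dataset by its vector of counts and use the following form of the definition.

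\begin{definition}[Differential Privacy]
For random variables $X,X'$, write $X\approx_{\eps,\delta}X'$ if $\Pr[X\in O]\le e^\eps\Pr[X'\in O]+\delta$ for every event $O$, and likewise with $X,X'$ exchanged. An algorithm $\mathcal A$ is \emph{$(\eps,\delta)$-DP} if $\mathcal A(\bx)\approx_{\eps,\delta}\mathcal A(\bx')$ whenever $\|\bx-\bx'\|_1=1$.
\end{definition}

\paragraph*{Counts in Trees.}
Records are often organized in a public hierarchy, such as nested regions or prefixes of strings, and a count is wanted for every member of the hierarchy. Let $\T$ be a public rooted tree of any arity. Its \emph{depth} $d$ is the number of nodes on a longest root-to-leaf path.

\begin{problem}[Tree Aggregation]
The input $\bx$ places $x_v\in\N$ records at each leaf $v$ of $\T$. The \emph{weight} $w_u$ of a node $u$ is the number of records in its subtree. The task is to privately output an estimate $\tilde w_u$ for every node $u$.
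\end{problem}

\paragraph*{Error Measure.}
Ghazi, Kamath, Kumar, Manurangsi and Wu \cite{GKKMW23} proposed charging an estimate only for the part of its error that exceeds an $\alpha$ fraction of the true count.

\begin{definition}[\cite{GKKMW23}]
The \emph{$\alpha$-$\mRMSE$} of a tree aggregation algorithm is
\[
\sup_{\bx}\ \max_{u}\ \sqrt{\E\Big[\big(|\tilde w_u-w_u|-\alpha w_u\big)_+^2\Big]},
\qquad\text{where }(a)_+=\max\{a,0\}.
\]
\end{definition}

They settled the dependence on $d$ when $\delta=0$ and when $\alpha=0$. In the remaining case, their main theorem gives $\alpha$-$\mRMSE$ $O(\alpha^{-3}\eps^{-1}\log(2d/\delta))$ for $\eps\le1$. They asked whether the dependence on $d$ or on $\alpha$ can be improved, and named $\frac1\alpha\log^*d$ as a possibility.

Later work concentrated on the main subroutine of their algorithm, which classifies every node as above or below a threshold, up to an additive margin. The corrected hierarchical heavy hitters algorithm of Biswas et al.\ \cite{BCKSZ25} gives a margin logarithmic in $d$. Lebeda et al.\ \cite{LECB26} reduced this to about $\sqrt{\log d}$, and Bao, Cormode, Xiao and Yu \cite{BCXY26} recently reached $\log\log d$. Since estimation reduces to classification \cite{GKKMW23}, we regard $\log\log d$ as the bound to beat for both problems.

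\subsection{Our Results}

Throughout, $\eps\in(0,1]$ and $\delta\in(0,1/2]$. Let $\twr_1(x)=x$ and $\twr_{j+1}(x)=2^{\twr_j(x)}$, and define
\[
\lambda=\lambda(d,\delta)=\min\{j\ge1: d\le\twr_j(1/\delta)\},
\qquad L=\log(2/\alpha).
\]
Thus $1+\log^*d-\log^*(1/\delta)\le\lambda\le1+\log^*d$. Table~\ref{tab:overview} compares our bounds with earlier ones.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.45}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Task} & \textbf{Error} & \textbf{Reference}\\
\hline
Estimation & $O\big(\alpha^{-3}\eps^{-1}\log(2d/\delta)\big)$ & \cite{GKKMW23}\\
($\alpha$-$\mRMSE$) & $\Theta\Big(\eps^{-1}\big(\lambda\log(1/\delta)+L\sqrt{\min\{L,\log(1/\delta)\}}\big)\Big)$ & Theorems~\ref{thm:upper}, \ref{thm:lower}\\
\hline
Classification & $\tilde O_{\eps,\delta}(\sqrt{\log d})$ & \cite{LECB26}\\
(margin) & $O_{\eps,\delta}(\log\log d)$ & \cite{BCXY26}\\
 & $\Theta\big(\eps^{-1}\lambda\log(1/\delta)\big)$ & Theorems~\ref{thm:class}, \ref{thm:lower}\\
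\hline
\end{tabular}
\caption{Old and new bounds. The lower bounds hold under the conditions of Theorem~\ref{thm:lower}.}
\label{tab:overview}
\end{table}

Our main result answers both parts of the question of \cite{GKKMW23}.

\begin{theorem}[Informal; see Theorem~\ref{thm:upper}]\label{thm:informal}
Tree aggregation has an efficient $(\eps,\delta)$-DP algorithm whose $\alpha$-$\mRMSE$ is
\begin{equation}\label{eq:main}
O\left(\frac{\lambda\log(1/\delta)+L\sqrt{\min\{L,\log(1/\delta)\}}}{\eps}\right).
\end{equation}
\end{theorem}

The gain in $d$ costs nothing in $\delta$. For any $i\ge1$, either $\lambda\le i+1$, or the $i$-fold logarithm satisfies $\log^{(i)}d>\twr_{\lambda-1-i}(1/\delta)\ge(\lambda-1-i)/\delta$. In the second case,
\[
\lambda\log(1/\delta)\le(i+1)\log(1/\delta)+\log^{(i)}d.
\]
Taking $i=1$ shows that \eqref{eq:main} is never of larger order than the bound of \cite{GKKMW23}. Our next result shows that it is the right order.

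\begin{theorem}[Informal; see Theorem~\ref{thm:lower}]
If $\alpha\le1/2$, $\delta$ is polynomially small in $\eps/\lambda$, and $d\ge\max\{1/\alpha,\log(1/\delta)\}$, then \eqref{eq:main} is optimal up to a constant factor, even for binary trees.
\end{theorem}

We also improve on \cite{BCXY26} in the classification problem as posed there.

\begin{theorem}[Informal; see Theorems~\ref{thm:class} and~\ref{thm:lower}]
For any threshold, an $(\eps,\delta)$-DP algorithm can classify all nodes simultaneously, with probability one, within margin $O(\lambda\log(1/\delta)/\eps)$. This margin is optimal under the same conditions on $\delta$ and $d$.
\end{theorem}

The lower bounds need some restriction on $\delta$, because an error of order $1/\delta$ can be achieved with no dependence on $d$ (Remark~\ref{rmk:delta}). Comparisons of the dependence on $d$ should therefore be read among bounds that are polylogarithmic in $1/\delta$.

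\subsection{Proof Overview}

\paragraph*{Upper Bound.}
The algorithm has two parts: a reduction and a subroutine that finds hull points.

\smallskip
\textbf{Reduction.}
We list the records in depth-first order and cut the list into slices of $m$ records. From each slice we privately compute a \emph{hull point}, that is, a node of the smallest connected subtree containing the slice. These nodes and their lowest common ancestors form a \emph{skeleton}. Every weight is within $O(m)$ of zero or of the weight of a skeleton node, and a node of weight $w$ has $O(1+w/m)$ skeleton nodes below it. It remains to answer interval queries on the skeleton. Long intervals have large weight and can absorb a large error, so $O(L)$ levels of the binary tree mechanism \cite{DNPR10,CSS11} suffice.

\smallskip
\textbf{Hull points.}
We map the records to a multiset of depths by trimming every weight by a fixed amount. Any depth within the range of this multiset leads to a hull point. Placing the possible depths in a balanced search tree gives an instance of the same problem with depth about $\log d$, so the recursion has $\lambda$ rounds.

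Each round consumes a slice of the data. The difficulty is that one new record can shift every slice. We therefore follow each slice, whose size is \emph{fixed}, by a \emph{discarded buffer} of random size. The first slice that changes is determined before its buffer is drawn, and lengthening that buffer by one makes all later data identical. Only one slice incurs a privacy cost, and $m=O(\lambda\log(1/\delta)/\eps)$ records suffice.

\paragraph*{Lower Bound.}
For the first term of \eqref{eq:main}, we run the Ramsey argument of Alon, Livni, Malliaris and Moran \cite{ALMM19} on groups of $\Theta(\log(1/\delta)/\eps)$ identical records. When $\lambda$ is bounded, we use a version of the packing argument of \cite{GKKMW23} instead. The second term follows by a short reduction from the recent prefix-sum lower bound of Harrison and Leeman \cite{HL26}.

\subsection{Relation Between Tree Aggregation and the Interior Point Problem}

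On a path, a hull point is a number between the smallest and the largest record. Finding one is the \emph{interior point problem} of Bun et al.\ \cite{BNSV15}, and our subroutine builds on the literature for that problem. Recursion to a logarithmically smaller domain originates in \cite{BNS13,BNSV15}. Passing to depths, and decoding with a slice of extreme records, come from the \textsf{TreeLog} algorithm of Kaplan et al.\ \cite{KLMNS20}. Cohen et al.\ \cite{CLNSS23} stop the recursion at a balanced node, as we do, and analyze slices of noisy size; see also \cite{SS21}. Yan \cite{Yan25} selects a depth and then a node of that depth in order to learn classes of VC dimension one.

For a domain $X$ and failure probability $\beta$, the algorithm of \cite{CLNSS23} uses
\[
O\Big(\eps^{-1}\log^*|X|\cdot\log^2\frac{\log^*|X|}{\beta\delta}\Big)
\]
records, which is the best bound we know of. Using it as a black box would not give the dependence on $\delta$ in \eqref{eq:main}. The buffers remove the extra logarithm: on a path, Theorem~\ref{thm:hull} solves the interior point problem with $O(\eps^{-1}\log^*|X|\cdot\log(1/\delta))$ records and never fails.

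Partitioning the domain privately and then applying the binary tree mechanism is a known way to release thresholds \cite{BNSV15,DNRR15}. As explained in \cite{GKKMW23}, applying such results to the leaves of $\T$ gives an error that grows with the number of records and the number of leaves. Our skeleton avoids both dependences.

\subsection*{Paper Organization.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:slicing} analyzes the buffers. The algorithms are in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. Section~\ref{sec:conc} lists what remains open. Three proofs are deferred to Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

Here $\log$ has base $2$, $\ln$ has base $e$, $\N=\{0,1,\dots\}$, and $[n]=\{1,\dots,n\}$. Constants hidden by $O(\cdot)$ and $\Omega(\cdot)$ are absolute. For a multiset $D$, we write $D+x$ for $D$ with one more copy of $x$. Two multisets of the same size \emph{differ by a replacement} if changing at most one element turns one into the other.

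\subsection{Trees}

The root has depth $1$, and every node is its own ancestor and descendant. The set of descendants of $u$ is $\T_u$. We fix a preorder of the nodes, so the root is smallest and each $\T_u$ is an interval. A tree is \emph{binary} if each node has at most two children.

Our subroutines allow records at internal nodes. For a multiset $D$ of nodes, $w_u(D)$ counts the elements of $D$ in $\T_u$. If $D$ is nonempty, $\lca(D)$ is its lowest common ancestor, and
\[
\hull(D)=\{v\in\T_{\lca(D)}: w_v(D)\ge1\}.
\]
A node of positive weight is either in $\hull(D)$ or a proper ancestor of $\lca(D)$.

\subsection{Tools from Differential Privacy}

The next two facts are standard; see \cite{DR14,Vad17}.

\begin{fact}\label{fct:basic}
The relation $\approx_{\eps,\delta}$ is preserved by post-processing and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item \emph{Group privacy.} If $X_{i-1}\approx_{\eps,\delta}X_i$ for all $i\in[g]$, then $X_0\approx_{g\eps,\delta_g}X_g$, where $\delta_g=\delta\sum_{i=0}^{g-1}e^{i\eps}\le e^{g\eps}\delta/\eps$.
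\item \emph{Composition.} Let $X\approx_{\eps_1,\delta_1}X'$ be discrete. Suppose that $(Y\mid X=a)\approx_{\eps_2,\delta_2}(Y'\mid X'=a)$ for every $a$ in the support of both. Then $(X,Y)\approx_{\eps_1+\eps_2,\delta_1+\delta_2}(X',Y')$.
\end{enumerate}
\end{fact}

In (b), a value $a$ in only one support needs no assumption, since the missing conditional distribution can be defined to equal the other one.

\begin{fact}[Laplace and Gaussian Mechanisms]\label{fct:mech}
Let $\eps<1$. Suppose that adding a record changes at most $H$ coordinates of a vector, each by at most $1$. Adding independent centered noise to the coordinates is $(\eps,\delta)$-DP if the noise is Laplace with variance $2H^2/\eps^2$, or Gaussian with variance $2H\ln(1.25/\delta)/\eps^2$.
\end{fact}

We also use a shifted, truncated discrete Laplace distribution. Put $B=2\lceil\ln(1/\delta)/\eps\rceil$, so that $1/\eps\le B\le5\ln(1/\delta)/\eps$. Let $\Noise$ be the distribution on $\{0,\dots,B\}$ with mass proportional to $e^{-\eps|z-B/2|}$. Adjacent masses are within a factor $e^\eps$, and each endpoint has mass at most $\delta$. This gives the next fact.

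\begin{fact}\label{fct:noise}
If $\xi\sim\Noise$ and $a,a'$ are integers with $|a-a'|\le1$, then $a+\xi\approx_{\eps,\delta}a'+\xi$.
\end{fact}

The last tool is the exponential mechanism \cite{MT07} restricted to positive scores, as in the choosing mechanism of \cite{BNS13}. For a function $q$ from a finite set to $\N$, let $\mathsf{Select}(q)$ sample $y$ from $\{y:q(y)>0\}$ with probability proportional to $e^{\eps q(y)}$.

\begin{lemma}[Proof in Appendix~\ref{app:select}]\label{lem:select}
Suppose that $|q-q'|\le1$ pointwise, and that each of $q,q'$ is positive on at most $P$ points and has maximum at least $1+\ln(P/\delta)/\eps$. Then $\mathsf{Select}(q)\approx_{2\eps,4\delta}\mathsf{Select}(q')$.
\end{lemma}

Dividing $\eps$ and $\delta$ by constants does not increase $\lambda$, and it changes our upper bounds by only a constant factor. It therefore suffices to prove $(O(\eps),O(\delta))$-DP.

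\section{Slicing with Buffers}\label{sec:slicing}

Both parts of our algorithm use the following process, a variant of Reorder-Slice-Compute \cite{CLNSS23}. Fix a slice size $s\ge1$ and maps $\Phi_1,\dots,\Phi_r$. Each $\Phi_j$ sends multisets to multisets over a totally ordered set and is \emph{incremental}: adding one element to its argument adds one element to its value.

Given $D_1=D$ and buffer sizes $\bz\in\{0,\dots,B\}^r$, define for $j=1,\dots,r$
\begin{align*}
E_j&=\Phi_j(D_j),\\
S_j&=\text{the $s$ largest elements of }E_j,\\
D_{j+1}&=E_j\text{ without its $s+z_j$ largest elements}.
\end{align*}
We only use inputs for which $|E_j|\ge s+B$ for all $j$ and $\bz$. Let $\run(D,\bz)$ be the list of all the $D_j$ and $S_j$.

\begin{definition}
The runs $\run(D,\bz)=(D_j,S_j)_j$ and $\run(D',\bz')=(D'_j,S'_j)_j$ are \emph{aligned} if
\begin{itemize}
\item for every $j\le r+1$, $D'_j$ equals $D_j$ or $D_j$ plus one element; and
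\item $S_j=S'_j$ for all but at most one $j$, and for that $j$ they differ by a replacement.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:slicing}
Let $D'=D+x$. Let $\mathcal B$ be a randomized algorithm such that $\mathcal B(\run(D,\bz))\approx_{\eps',\delta'}\mathcal B(\run(D',\bz'))$ for all fixed $\bz,\bz'$ that make the two runs aligned. Then, for $\bm Z\sim\Noise^r$,
\[
\mathcal B(\run(D,\bm Z))\approx_{\eps+\eps',\,\delta+\delta'}\mathcal B(\run(D',\bm Z)).
\]
\end{lemma}

\begin{proof}
For each $\bz$, let $j^*(\bz)$ be the first $j$ at which $\run(D,\bz)$ and $\run(D',\bz)$ have different slices, or $\infty$ if there is none. Whether $j^*(\bz)=j$ depends only on $z_1,\dots,z_{j-1}$. Let $\pi(\bz)$ be $\bz$ with coordinate $j^*(\bz)$ increased by one, and let $\pi(\bz)=\bz$ if $j^*(\bz)=\infty$. Changing that coordinate does not change $j^*$, so $\pi$ is a bijection from
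\[
G=\{\bz: j^*=\infty\text{ or }z_{j^*}<B\}
\qquad\text{to}\qquad
G'=\{\bz: j^*=\infty\text{ or }z_{j^*}>0\}.
\]
It changes the mass $p(\bz)=\Pr[\bm Z=\bz]$ by a factor of at most $e^\eps$. Since $Z_j$ is independent of the event $j^*(\bm Z)=j$, each of $G$ and $G'$ has probability at least $1-\delta$.

We claim that $\run(D,\bz)$ and $\run(D',\pi(\bz))$ are aligned for all $\bz\in G$. Deleting a fixed number of largest elements is an incremental map. Hence, up to and including round $j^*$, each $D'_j$ and $E'_j$ is obtained from $D_j$ and $E_j$, respectively, by adding one element. This proves the claim if $j^*=\infty$.

Otherwise, list $E_{j^*}$ as $e_1\ge e_2\ge\cdots$ and $E'_{j^*}$ as $e'_1\ge e'_2\ge\cdots$. The slices differ, so the added element exceeds $e_s$. Thus the slices differ by a replacement, and $e'_{i+1}=e_i$ for all $i\ge s$. The second run deletes one more element than the first, so $D'_{j^*+1}=D_{j^*+1}$. From then on the runs coincide, which proves the claim.

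For any event $O$, we conclude that
\begin{align*}
\Pr[\mathcal B(\run(D,\bm Z))\in O]
&\le\delta+\sum_{\bz\in G}p(\bz)\Big(e^{\eps'}\Pr[\mathcal B(\run(D',\pi(\bz)))\in O]+\delta'\Big)\\
&\le\delta+\delta'+e^{\eps+\eps'}\Pr[\mathcal B(\run(D',\bm Z))\in O].
\end{align*}
The opposite inequality follows in the same way from $G'$ and $\pi^{-1}$.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

This section proves the following two results. Both hold for every tree of depth at most $d$, every $\eps\in(0,1]$, and every $\delta\in(0,1/2]$. The algorithms use a number of arithmetic and sampling operations polynomial in the size of $\T$, the number of records, and $\log(1/\delta)/\eps$.

\begin{theorem}\label{thm:upper}
For every $\alpha\in(0,1)$ and $L=\log(2/\alpha)$, some $(\eps,\delta)$-DP tree aggregation algorithm has $\alpha$-$\mRMSE$
\[
O\left(\frac{\lambda(d,\delta)\log(1/\delta)+L\sqrt{\min\{L,\log(1/\delta)\}}}{\eps}\right).
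\]
\end{theorem}

A set of nodes \emph{classifies at threshold $\tau$ with margin $\Delta$} if it contains every $u$ with $w_u\ge\tau+\Delta$ and no $u$ with $w_u<\tau-\Delta$.

\begin{theorem}[Proof in Appendix~\ref{app:class}]\label{thm:class}
For every $\tau\ge0$, some $(\eps,\delta)$-DP algorithm always outputs an ancestor-closed set that classifies at threshold $\tau$ with margin $O(\lambda(d,\delta)\log(1/\delta)/\eps)$.
\end{theorem}

We find hull points in Section~\ref{sec:hull}, build the skeleton in Section~\ref{sec:skeleton}, and estimate the weights in Section~\ref{sec:together}.

\subsection{A Hull Point Problem}\label{sec:hull}

\begin{problem}\label{prob:hull}
Given a multiset $D$ of $m$ nodes of $\T$, output a node of $\hull(D)$.
\end{problem}

\begin{theorem}\label{thm:hull}
There are an integer $m$ with $8B\le m=O(\lambda\log(1/\delta)/\eps)$ and an algorithm $\mathsf{HullPoint}$ that always solves Problem~\ref{prob:hull} on trees of depth at most $d$. If $D$ and $D'$ differ by a replacement, then $\mathsf{HullPoint}(D)\approx_{\eps,\delta}\mathsf{HullPoint}(D')$.
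\end{theorem}

We first give the map that passes from nodes to depths.

\begin{lemma}\label{lem:depths}
Let $h\in\N$, and let $D$ be a multiset of more than $h$ nodes in a tree of depth at most $d$. There is a unique multiset $\Phi(D)$ over $[d]$ such that, for every $\ell\in[d]$, the number of its elements that are at least $\ell$ is
\[
F(\ell)=\sum_{u:\,\depth(u)=\ell}(w_u(D)-h)_+.
\]
It has $|D|-h$ elements, and $\Phi$ is incremental. If $\min\Phi(D)\le\ell\le\max\Phi(D)$, then some node of depth $\ell$ has weight more than $h$, and every such node lies in $\hull(D)$.
\end{lemma}

\begin{proof}
The sum of $(w_c-h)_+$ over the children $c$ of a node $u$ is at most $(w_u-h)_+$. So $F$ is nonincreasing and defines a multiset, of size $F(1)=|D|-h$.

Adding a record $x$ increases $F(\ell)$ by one if $x$ has an ancestor of depth $\ell$ whose weight in $D$ is at least $h$. Otherwise it leaves $F(\ell)$ unchanged. The depths at which $F$ increases form an interval $\{1,\dots,\ell^*\}$ with $\ell^*\ge1$. Hence $\Phi(D+x)=\Phi(D)+\ell^*$.

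If $\ell\le\max\Phi(D)$, then $F(\ell)>0$, which gives a node of depth $\ell$ and weight more than $h$. Finally, $F(\depth(\lca(D)))=|D|-h$, so $\min\Phi(D)\ge\depth(\lca(D))$. A node of positive weight and depth at least $\min\Phi(D)$ therefore lies in $\hull(D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
Set
\[
t=\lceil20\ln(1/\delta)/\eps\rceil,\qquad m=6\lambda t.
\]
Then $t>B$ and $m\ge8B$. If $\delta>\eps/\lambda$, then $m>1/\delta$, and it suffices to output a uniformly random element of $D$. So assume $\delta\le\eps/\lambda$. We analyze the algorithm on inputs of size $m$ and $m+1$.

\smallskip
\textbf{The trees.}
Let $\T^1=\T$ and $d_1=d$. For $j\in[\lambda]$, let $\T^{j+1}$ be a balanced binary search tree with node set $[d_j]$ and depth $d_{j+1}=\lfloor\log d_j\rfloor+1$. The descendants of any node of $\T^{j+1}$ form an interval of integers.

Write $a_j=\log^{(j-1)}d$. Then $a_j>1/\delta\ge2$ for $j<\lambda$, and $a_\lambda\le1/\delta$. By induction, $d_j\le a_j+2$ for $j\le\lambda$, since $d_j\le a_j+2\le2a_j$ implies $d_{j+1}\le a_{j+1}+2$. So the last tree $\T^{\lambda+1}$ has $d_\lambda\le2/\delta$ nodes.

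Let $\Phi_j$ be the map of Lemma~\ref{lem:depths} for $\T^j$ with $h=2t$. We run the process of Section~\ref{sec:slicing} with these maps, with $r=\lambda$ and $s=t$, and with the usual order on integers. We view $D_{j+1}$ as a multiset of nodes of $\T^{j+1}$. A round loses at most $2t+t+B\le4t$ elements. Hence the process is well defined and $|D_{\lambda+1}|\ge2t$.

\smallskip
\textbf{The scores.}
Weights in $\T^j$ are taken with respect to $D_j$. For $j\le\lambda$ and $v\in\T^j$, let $b_j(v)$ be the second largest weight among the children of $v$, or $0$ if $v$ has fewer than two children. In the last tree, let
\[
b_{\lambda+1}(v)=\min\Big\{w_v,\ |D_{\lambda+1}|-\max_{c\text{ child of }v}w_c\Big\},
\]
where an empty maximum is $0$. Put $\Gamma_j=\max_vb_j(v)$, and for $j\in[\lambda+1]$ and $v\in\T^j$ define
\[
q(j,v)=\big(\min\{b_j(v),\ 2t-\Gamma_1,\ \dots,\ 2t-\Gamma_{j-1}\}\big)_+.
\]
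This function has three properties.
\begin{enumerate}[label=(Q\arabic*)]
\item \emph{If $q(j,v)>0$, then $v\in\hull(D_j)$, and for each $i<j$ no two nodes of the same depth in $\T^i$ both have weight more than $2t$.}
Indeed, $b_j(v)>0$ implies that $v$ has positive weight and that no child of $v$ has all of $D_j$ below it. So $v\in\hull(D_j)$. If two such nodes existed in $\T^i$, their lowest common ancestor would give $\Gamma_i>2t$.

\item \emph{The maximum of $q$ is at least $t$.}
A deepest node of $\T^{\lambda+1}$ with weight at least $|D_{\lambda+1}|/2$ shows that $\Gamma_{\lambda+1}\ge t$. Take the first $j$ with $\Gamma_j\ge t$, and a node $v$ that maximizes $b_j$.

\item \emph{The function $q$ is positive on at most $\delta^{-10}$ pairs.}
For $j\le\lambda$, the nodes with $b_j>0$ are the branching nodes in a union of at most $m+1$ root paths, so there are at most $m$ of them. Using $t\le20/(\eps\delta)$ and $\lambda/\eps\le1/\delta$, the total is at most $\lambda m+2/\delta\le122/\delta^3\le\delta^{-10}$.
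\end{enumerate}
Algorithm~\ref{alg:hull} selects one pair and then works back to $\T^1$.

\begin{algorithm}[ht]
\caption{\textsf{HullPoint}}\label{alg:hull}
\DontPrintSemicolon
\KwIn{a multiset $D$ of nodes of $\T$}
\KwOut{a node of $\hull(D)$}
Draw $\bz\sim\Noise^\lambda$, and compute $\run(D,\bz)$ and $q$\;
$(J,v_J)\gets\mathsf{Select}(q)$\;
\For{$j=J-1,J-2,\dots,1$}{
Let $C_j\subseteq[d_j]$ consist of $v_{j+1}$ and its numerically smallest and largest descendants in $\T^{j+1}$\;
Accept each $y\in C_j$ for which $|\{e\in S_j:e\ge y\}|+\xi>B$, using a fresh $\xi\sim\Noise$ each time\;
$\ell_j\gets$ the largest accepted element of $C_j$\;
$v_j\gets$ the node of $\T^j$ with depth $\ell_j$ and weight more than $2t$\;
}
\Return{$v_1$}
\end{algorithm}

\smallskip
\textbf{Correctness.}
We show by downward induction that $v_j$ is well defined and lies in $\hull(D_j)$. For $j=J$ this is (Q1). Suppose that $v_{j+1}\in\hull(D_{j+1})$. Then some $y^*\in C_j$ satisfies $\min D_{j+1}\le y^*\le\max D_{j+1}$:
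\begin{itemize}
\item \textsc{Case $v_{j+1}=\lca(D_{j+1})$.} Either $v_{j+1}\in D_{j+1}$, or both of its child subtrees meet $D_{j+1}$. Take $y^*=v_{j+1}$.
\item \textsc{Case $v_{j+1}\ne\lca(D_{j+1})$.} The interval of descendants of $v_{j+1}$ contains one element of $D_{j+1}$ and misses another. Take the endpoint of the interval that lies between them.
\end{itemize}
All $t>B$ elements of $S_j$ are at least $\max D_{j+1}$, so $y^*$ is accepted. Hence $\ell_j\ge y^*\ge\min E_j$. A candidate larger than $\max E_j$ has count $0$ and is never accepted, so $\ell_j\le\max E_j$. By Lemma~\ref{lem:depths}, $v_j$ exists and lies in $\hull(D_j)$. It is unique by (Q1).

\smallskip
\textbf{Privacy.}
Let $|D|=m$ and $D'=D+x$, and fix two aligned runs. Between them, each $b_j(v)$ changes by at most $1$. The same is then true of each $\Gamma_j$ and each $q(j,v)$. Since $t\ge1+11\ln(1/\delta)/\eps$, properties (Q2) and (Q3) let us apply Lemma~\ref{lem:select}. So Line 2 costs $(2\eps,4\delta)$.

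Now consider round $j$ of the loop. Condition on a history that is possible in both runs, where the history consists of $J$ and all earlier nodes and test outcomes. The set $C_j$ is the same in both runs. If $S_j=S'_j$, the tests on Line 5 have the same distribution. For the at most one $j$ with $S_j\ne S'_j$, each of the at most three counts changes by at most $1$, so the tests cost $(3\eps,3\delta)$ by Fact~\ref{fct:noise}.

Line 7 costs nothing. Given a common value of $\ell_j$, the node $v_j$ of the first run has weight more than $2t$ in $D_j$, hence also in $D'_j\supseteq D_j$. By uniqueness, the second run picks the same node.

By Fact~\ref{fct:basic}(b), the total cost on aligned runs is $(5\eps,7\delta)$. Lemma~\ref{lem:slicing} then gives $(6\eps,8\delta)$ for $D$ and $D+x$. A replacement is an addition followed by a deletion, so it costs $(O(\eps),O(\delta))$ by Fact~\ref{fct:basic}(a). Rescaling $\eps$ and $\delta$ finishes the proof. The inequality $m\ge8B$ survives because rescaling does not decrease $t$.
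\end{proof}

\subsection{A Reduction from Estimation to Hull Points}\label{sec:skeleton}

From now on, $m$ and $\mathsf{HullPoint}$ are as in the statement of Theorem~\ref{thm:hull}. A \emph{skeleton} is a set $\K$ of nodes that contains the root and is closed under lowest common ancestors. If $\K\cap\T_u$ is nonempty, it contains its own lowest common ancestor $v$, and we put $\bar w_u=w_v$. If it is empty, we put $\bar w_u=0$.

\begin{algorithm}[ht]
\caption{\textsf{Skeleton}}\label{alg:skeleton}
\DontPrintSemicolon
\KwIn{a multiset $D$ of $n$ leaves of $\T$}
\KwOut{a skeleton $\K$}
$r\gets\lceil(n+\xi)/m\rceil$, where $\xi\sim\Noise$\;
Add $r(m+B)$ copies of the root to $D$\;
Draw $\bz\sim\Noise^r$, and form $S_1,\dots,S_r$ as in Section~\ref{sec:slicing}, using $s=m$, identity maps $\Phi_j$, and the preorder of $\T$\;
$y_j\gets\mathsf{HullPoint}(S_j)$, independently for each $j\in[r]$\;
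\Return{\textup{the closure $\K$ of $Y=\{\text{root},y_1,\dots,y_r\}$ under lowest common ancestors}}
\end{algorithm}

\begin{lemma}\label{lem:skeleton}
Algorithm~\ref{alg:skeleton} is $(3\eps,3\delta)$-DP. With probability one, every node $u$ satisfies
\[
|\K\cap\T_u|\le\frac{2w_u}{m}+4
\qquad\text{and}\qquad
0\le w_u-\bar w_u\le6m,
\]
where the weights count only the original records.
\end{lemma}

\begin{proof}
Line 1 costs $(\eps,\delta)$. Given $r$, the padded inputs still differ by one added element. On aligned runs, Line 4 costs $(\eps,\delta)$, because at most one slice changes and it changes by a replacement. The privacy claim follows from Lemma~\ref{lem:slicing} and Fact~\ref{fct:basic}(b).

The two bounds are trivial for a one-node tree, so assume that the root is not a leaf. List the padded input in decreasing order. The original records occupy the first $n$ positions, and the records in any preorder interval occupy consecutive positions.

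For the first bound, let $u$ be a node other than the root. If $y_j\in\T_u$, then $S_j$ meets $\T_u$, since $y_j$ is an ancestor of an element of $S_j$. At most $w_u/m+2$ slices meet $w_u$ consecutive positions, so $|Y\cap\T_u|\le w_u/m+2$. This also holds when $u$ is the root: at most $n/m+1$ slices contain an original record, and all other slices return the root. The set $\K\cap\T_u$ is the closure of $Y\cap\T_u$, and closing a set under lowest common ancestors at most doubles its size.

For the second bound, note that the first slice starts at position $1$, the last ends at position at least $rm\ge n$, and each gap has length at most $B\le m$. Hence any $3m$ consecutive positions among the first $n$ contain a whole slice. Also, a slice contained in $\T_u$ has its hull point in $\T_u$.
\begin{itemize}
\item \textsc{Case $\K\cap\T_u=\emptyset$.} No slice is contained in $\T_u$, so $w_u<3m$.
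\item \textsc{Case $\K\cap\T_u\ne\emptyset$.} Let $v=\lca(\K\cap\T_u)$. We may assume $v\ne u$, so $u$ is not the root. Suppose that $S_j$ is contained in $\T_u\setminus\T_v$. Then $y_j$ lies in $\T_u$ and is an ancestor of a node outside $\T_v$. So $y_j\in\T_u\setminus\T_v$, contrary to the choice of $v$. The set $\T_u\setminus\T_v$ is a union of two preorder intervals, and neither contains a slice. Hence $w_u-w_v<6m$.\qedhere
\end{itemize}
\end{proof}

Once $\K$ is public, the numbers $\bar w_u$ are interval sums of a histogram. List $\K$ in preorder as $v_1,\dots,v_{|\K|}$. Let $c_i$ count the original records whose lowest ancestor in $\K$ is $v_i$. Each record contributes to exactly one $c_i$. The set $I_u=\{i:v_i\in\T_u\}$ is an interval, and
\begin{equation}\label{eq:cells}
\bar w_u=\sum_{i\in I_u}c_i,
\qquad
|I_u|\le\frac{2w_u}{m}+4.
\end{equation}

\subsection{Putting Everything Together}\label{sec:together}

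\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By rescaling, it suffices to give a $(4\eps,4\delta)$-DP algorithm for $\eps\le1/4$. Compute $\K$ by Algorithm~\ref{alg:skeleton}, and set $H=\lceil2L\rceil$, so that $2^H\ge4/\alpha^2$. A \emph{block} is a dyadic interval contained in $[|\K|]$ whose length is one of $1,2,\dots,2^{H-1}$.

A record contributes to at most $H$ blocks. Release the sum of the $c_i$ over every block, using whichever noise in Fact~\ref{fct:mech} has the smaller variance. That variance is
\[
\sigma^2=2H\min\{H,\ln(1.25/\delta)\}/\eps^2.
\]
The two stages together are $(4\eps,4\delta)$-DP.

Each interval $I_u$ is a disjoint union of at most $|I_u|/2^{H-1}$ blocks of the largest length and at most two blocks of each smaller length. Let $\tilde w_u$ be the sum of their released values. By \eqref{eq:cells}, the number of these blocks is at most
\[
2(H-1)+\frac{2w_u/m+4}{2^{H-1}}\le2H+\frac{\alpha^2w_u}{m}.
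\]

Condition on $\K$, and write $\|X\|=\sqrt{\E[X^2]}$. We have $\tilde w_u-\bar w_u=X_1+X_2$, where $X_1$ is a sum of at most $2H$ independent noises and $X_2$ is a sum of $N\le\alpha^2w_u/m$ independent noises. By Lemma~\ref{lem:skeleton},
\begin{equation}\label{eq:split}
\big\|(|\tilde w_u-w_u|-\alpha w_u)_+\big\|\le6m+\sqrt{2H}\,\sigma+\big\|(|X_2|-\alpha w_u)_+\big\|.
\end{equation}
The last term vanishes if $w_u=0$, so assume $w_u>0$. Either kind of noise has fourth moment at most $6\sigma^4$, which gives $\E[X_2^4]\le6N^2\sigma^4$. Since $(|x|-a)_+\le x^2/(4a)$ for $a>0$, and $m\ge1/\eps$,
\[
\big\|(|X_2|-\alpha w_u)_+\big\|
\le\frac{\sqrt6\,N\sigma^2}{4\alpha w_u}
\le\frac{\alpha\sigma^2}{m}
\le\frac{2\alpha H^2}{\eps}
=O(1/\eps).
\]
The first two terms of \eqref{eq:split} have the orders of the two terms in the theorem. The bound holds for every possible $\K$, so it also holds without the conditioning.
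\end{proof}

\section{Lower Bounds}\label{sec:lower}

We now show that Theorems~\ref{thm:upper} and~\ref{thm:class} are tight.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c\in(0,1)$ with the following property. Let $\eps\in(0,1]$ and $\lambda=\lambda(d,\delta)$, and suppose that
\begin{equation}\label{eq:regime}
0<\delta\le(c\eps/\lambda)^4
\qquad\text{and}\qquad
d\ge\log(1/\delta).
\end{equation}
\begin{enumerate}[label=(\alph*)]
\item If $1/d\le\alpha\le1/2$, then on some binary tree of depth at most $d$, every $(\eps,\delta)$-DP tree aggregation algorithm has $\alpha$-$\mRMSE$
\[
\Omega\left(\frac{\lambda\log(1/\delta)+L\sqrt{\min\{L,\log(1/\delta)\}}}{\eps}\right).
\]
\item On some binary tree of depth at most $d$, any margin that $(\eps,\delta)$-DP algorithms can achieve at every threshold, with probability at least $0.99$, is $\Omega(\lambda\log(1/\delta)/\eps)$.
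\end{enumerate}
\end{theorem}

We assume \eqref{eq:regime} throughout this section. Choosing $c$ small makes $\delta$ smaller than any required absolute constant.

The main hard instance is the \emph{caterpillar} of depth $d$. It consists of a path $u_1,\dots,u_{d-1}$ starting at the root, with one leaf attached to each $u_i$. A record at the leaf of $u_i$ has \emph{position} $i$. Thus the weight of $u_y$ is the number of records with position at least $y$.

\subsection{Dependence on the Depth}

We prove the bound for a task that both estimation and classification solve. An \emph{$n$-detector} labels every node $0$ or $1$. On every input, each fixed node of weight $0$ must get label $0$ with probability at least $0.99$, and each fixed node of weight at least $n$ must get label $1$ with probability at least $0.99$.

\begin{lemma}[Proof in Appendix~\ref{app:packing}]\label{lem:packing}
On some complete binary tree of depth at most $\log(1/\delta)$, every $(\eps,\delta)$-DP $n$-detector has $n=\Omega(\log(1/\delta)/\eps)$.
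\end{lemma}

To gain the factor $\lambda$, we use the Erd\H{o}s--Rado bound in the form stated in \cite{ALMM19}.

\begin{theorem}[\cite{ER52}]\label{thm:ramsey}
Let $N>r\ge2$ and $Q\ge2$ be integers. Color the $r$-subsets of a set of size at least $\twr_r(3NQ\log Q)$ with $Q$ colors. Then there is a subset of size $N$ all of whose $r$-subsets have the same color.
\end{theorem}

The next proof follows \cite{ALMM19}, including its use of repetition and binary search. The change is that each point becomes a group of identical records, which supplies the factor $\log(1/\delta)/\eps$ without increasing the height of the tower. For related lower bounds on releasing all thresholds simultaneously, see \cite{BNSV15,Vad17}.

\begin{lemma}\label{lem:ramsey}
If $\lambda\ge5$, then every $(\eps,\delta)$-DP $n$-detector on the caterpillar of depth $d$ has $n>(\lambda-4)\lfloor\ln(1/\delta)/(8\eps)\rfloor$.
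\end{lemma}

\begin{proof}
Put
\[
k=\lambda-4,\qquad
g=\Big\lfloor\frac{\ln(1/\delta)}{8\eps}\Big\rfloor,\qquad
\gamma=\frac1{10k},\qquad
b=\lceil1/\delta\rceil,\qquad
M=2^b,
\]
and suppose that $n\le kg$. By \eqref{eq:regime}, $k\le\eps\delta^{-1/4}$. For a set $A$ of $k$ positions, let $\bx^A$ place $g$ records at each position in $A$.

\smallskip
\textbf{A homogeneous set.}
Consider a set $A=\{a_0<\dots<a_k\}\subseteq[d-1]$. For $0\le i\le k$, let $p_i(A)$ be the probability that $u_{a_i}$ is labeled $1$ on input $\bx^{A\setminus\{a_i\}}$. Color $A$ by the vector $(\lfloor p_i(A)/\gamma\rfloor)_{i}$. There are at most $Q=(10k+1)^{k+1}$ colors.

Let $N=2M+k$. Then $3NQ\log Q=2^{O(1/\delta)}$, whereas the definition of $\lambda$ gives
\[
d>\twr_{\lambda-1}(1/\delta)=\twr_{k+1}\big(2^{2^{1/\delta}}\big).
\]
For small $\delta$, Theorem~\ref{thm:ramsey} therefore gives a set $W$ of $N$ positions and numbers $\bar p_0,\dots,\bar p_k$ such that $\bar p_i\le p_i(A)<\bar p_i+\gamma$ for all $i$ and all $(k+1)$-subsets $A$ of $W$.

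The node that defines $p_0(A)$ has weight $kg\ge n$, and the node that defines $p_k(A)$ has weight $0$. Hence $\bar p_0-\bar p_k\ge0.98-\gamma\ge5k\gamma$. Fix $i\in[k]$ with $\bar p_{i-1}\ge\bar p_i+5\gamma$.

\smallskip
\textbf{Identifying the input.}
Let $A_0$ consist of the $i-1$ smallest and the $k-i$ largest elements of $W$. From the remaining elements, choose
\[
\rho_1<y_1<\rho_2<\dots<y_{M-1}<\rho_M,
\]
and write $\bx^j=\bx^{A_0\cup\{\rho_j\}}$. On input $\bx^j$, the node $u_{y_a}$ is labeled $1$ with probability at least $\bar p_{i-1}\ge\bar p_i+5\gamma$ if $a<j$, and with probability at most $\bar p_i+\gamma$ if $a\ge j$.

Run the detector $s=\lceil\ln(2b)/(8\gamma^2)\rceil$ times independently. Declare ``$a<j$'' when the fraction of runs that label $u_{y_a}$ with $1$ exceeds $\bar p_i+3\gamma$. By Hoeffding's inequality, each fixed comparison is wrong with probability at most $e^{-8\gamma^2s}\le1/(2b)$. A binary search over $[M]$ returns $j$ whenever the $b$ comparisons on the correct search path are right, and that path is determined by $j$. So the search outputs $j$ on input $\bx^j$ with probability at least $1/2$.

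\smallskip
\textbf{The contradiction.}
Some $j$ is output with probability at most $2^{-b}$ on input $\bx^1$. We have $\|\bx^j-\bx^1\|_1\le2g$ and $e^{2g\eps}\le\delta^{-1/4}$. Group privacy and composition over the $s$ runs give
\[
\frac12\le\delta^{-s/4}\,2^{-b}+\frac{s\,\delta^{3/4}}{\eps}.
\]
Here $s=O(k^2\log(1/\delta))=O(\eps^2\delta^{-1/2}\log(1/\delta))$. The right side is therefore at most
\[
2^{O(\delta^{-1/2}\log^2(1/\delta))-1/\delta}+O\big(\delta^{1/4}\log(1/\delta)\big),
\]
which is less than $1/2$ for small $\delta$.
\end{proof}

\subsection{Dependence on the Multiplicative Error}

We use the following case of a theorem from a recent preprint of Harrison and Leeman. It is needed only for the second term of Theorem~\ref{thm:lower}(a).

\begin{theorem}[{\cite[Theorem 1]{HL26}}]\label{thm:HL}
There are absolute constants $c_0,C_0>0$ such that the following holds whenever $\eps\le1$, $0<\delta\le\min\{\eps,1/4\}$, and $N\eps\ge C_0$. For every $(\eps,\delta)$-DP algorithm that estimates all prefix sums of a vector in $\{0,1\}^N$, some input and some prefix have expected squared error at least
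\[
c_0\,\eps^{-2}\ln^2(N\eps)\,\big(1+\min\{\ln(N\eps),\ln(\eps/\delta)\}\big).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Lemma~\ref{lem:packing} if $\lambda\le4$, and Lemma~\ref{lem:ramsey} otherwise. This gives a binary tree of depth at most $d$ on which every $(\eps,\delta)$-DP $n$-detector has $n=\Omega(\lambda\log(1/\delta)/\eps)$. A classifier with margin $\Delta$ at threshold $\Delta+1$ is a $\lceil2\Delta+1\rceil$-detector, which proves (b).

For (a), it suffices to prove the two terms separately and take the harder of the two trees. Suppose that an algorithm has $\alpha$-$\mRMSE$ at most $\Delta$. By Markov's inequality, each node satisfies $|\tilde w_u-w_u|\le w_u/2+10\Delta$ with probability at least $0.99$. Labeling $u$ with $1$ exactly when $\tilde w_u>10\Delta$ gives a $(\lfloor40\Delta\rfloor+1)$-detector. This proves the first term.

For the second term, we may assume that $\alpha$ is below a small absolute constant, since otherwise the first term dominates. Consider an algorithm with $\alpha$-$\mRMSE$ at most $\Delta$ on the caterpillar. Let $p=\lfloor1/\alpha\rfloor-1\le d-1$, $g=\lceil1/\eps\rceil$, and $N=pg$. Split a vector in $\{0,1\}^N$ into $p$ consecutive groups of $g$ bits. For each $1$ in group $i$, place a record at position $p+1-i$. Changing a bit adds or removes one record.

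The weight of $u_{p+1-i}$ is the sum of the first $i$ groups. Every prefix sum is within $g$ of such a weight, and all weights are at most $N$. So we can privately estimate each prefix sum with root mean squared error at most $\Delta+\alpha N+g\le\Delta+4/\eps$. Now $N\eps\ge p\ge C_0$, $\ln p=\Omega(L)$, and $\ln(\eps/\delta)\ge\frac34\ln(1/\delta)$. Theorem~\ref{thm:HL} gives
\[
\Delta+4/\eps=\Omega\Big(L\sqrt{\min\{L,\log(1/\delta)\}}\big/\eps\Big).
\]
For small enough $\alpha$, the term $4/\eps$ is absorbed.
\end{proof}

\begin{remark}[The Restriction on $\delta$]\label{rmk:delta}
With $m=\lceil1/\delta\rceil+8B$, outputting a uniformly random record meets the correctness and privacy requirements of Theorem~\ref{thm:hull} on every tree. Sections~\ref{sec:skeleton} and~\ref{sec:together} use nothing else about $\mathsf{HullPoint}$. So the term $\lambda\log(1/\delta)/\eps$ in Theorem~\ref{thm:upper} can be replaced by $1/\delta+\log(1/\delta)/\eps$. For fixed $\eps$ and $\delta$, the error is then $O_{\eps,\delta}(\log(2/\alpha))$, independently of $d$. Hence the bound $O_{\eps,\delta}(1/\alpha)$, also raised as a possibility in \cite{GKKMW23}, does hold. Theorem~\ref{thm:lower} shows that any bound independent of $d$ must grow polynomially in $1/\delta$.
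\end{remark}

\section{Conclusions}\label{sec:conc}

We determined, up to a constant factor, the worst-case $\alpha$-$\mRMSE$ of approximate-DP tree aggregation when $\eps\le1$, $1/d\le\alpha\le1/2$, and \eqref{eq:regime} holds. The depth enters only through an iterated logarithm, and the multiplicative error only through a separate polylogarithmic term. The same method gives the optimal classification margin and saves a factor of $\log(1/\delta)$ for the interior point problem.

We do not claim tightness outside this range. For example, when $\alpha$ is very small compared with $1/d$, the Gaussian mechanism does better than \eqref{eq:main}, and the exact transition remains open. We also made no attempt to optimize constants, so the algorithms of \cite{LECB26,BCXY26} may well be more accurate at the depths that occur in practice.

\appendix
\section{Proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:select}}\label{app:select}

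\begin{proof}
For a set $O$, let $W(O)=\sum_{y\in O,\,q(y)>0}e^{\eps q(y)}$, and let $W$ be this sum over the whole domain. Define $W'(O)$ and $W'$ from $q'$ in the same way. The assumption on the maximum of $q$ gives $Pe^\eps\le\delta W$.

A point at which only one of $q,q'$ is positive has score $1$ under that function. At a point where both are positive, the two terms are within a factor $e^\eps$. Hence
\[
W(O)\le e^\eps W'(O)+Pe^\eps\le e^\eps W'(O)+\delta W,
\qquad
W'\le e^\eps W+Pe^\eps\le(e^\eps+\delta)W.
\]
It follows that
\[
\frac{W(O)}{W}\le e^\eps(e^\eps+\delta)\frac{W'(O)}{W'}+\delta\le e^{2\eps}\frac{W'(O)}{W'}+4\delta.
\]
The other direction is symmetric.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:class}}\label{app:class}

\begin{proof}
Take $m$ from Theorem~\ref{thm:hull} for depth $d+1$. Since $\lambda(d+1,\delta)\le\lambda(d,\delta)+1$, it suffices to achieve margin $O(m)$ with $(5\eps,5\delta)$-DP. Rounding $\tau$ to an integer changes the margin by at most one. If $\tau\le28m$, the set of all nodes has margin $28m$. So assume that $\tau$ is an integer larger than $28m$.

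\smallskip
\textbf{Coarse estimates.}
Compute a skeleton by Algorithm~\ref{alg:skeleton}, and release $c_i+\xi_i$ for each $i$, with independent $\xi_i\sim\Noise$. This costs $(4\eps,4\delta)$ in total. Let
\[
\hat w_u=6m+\sum_{i\in I_u}(c_i+\xi_i).
\]
Lemma~\ref{lem:skeleton}, \eqref{eq:cells}, and $m\ge8B$ give $w_u\le\hat w_u\le\frac54w_u+7m$ for all $u$. Define
\[
U=\{u:\hat w_u\ge\tau\},\qquad V=\{u:\hat w_u\ge3\tau/2\}.
\]
Both sets are ancestor-closed, because all summands are nonnegative. Nodes outside $U$ have weight less than $\tau$, and we exclude them from the output. Nodes in $V$ have weight at least $\frac45(\frac32\tau-7m)\ge\tau$, and we include them.

If $u$ has two descendants in $U$ with disjoint subtrees, then $\hat w_u\ge6m+2(\tau-6m)\ge3\tau/2$, so $u\in V$. Therefore $U\setminus V$ is a union of downward paths whose top nodes have disjoint subtrees. Each top node is the root or has its parent in $V$.

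\smallskip
\textbf{Cutting each path.}
Let $u_1,\dots,u_p$ be one of these paths, listed from the top. Give each record below $u_1$ the value $\max\{i:\text{the record is below }u_i\}$, and add $\tau+m$ values equal to $0$. For $i\in[p]$, exactly $w_{u_i}$ values are at least $i$.

Let $S$ consist of the values with ranks $\tau+1,\dots,\tau+m$ in decreasing order. Run $\mathsf{HullPoint}$ on $S$, viewing $\{0,\dots,p\}$ as a path. It returns some $i^*$ with $\min S\le i^*\le\max S$. We include $u_i$ exactly when $i\le i^*$, which keeps the output ancestor-closed. If $1\le i\le i^*$, then $i\le\max S$, so $w_{u_i}>\tau$. If $i>i^*$, then $i>\min S$, so $w_{u_i}<\tau+m$.

Given the coarse estimates, adding a record affects at most one path, and it changes that path's $S$ by a replacement. So this stage costs $(\eps,\delta)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:packing}}\label{app:packing}

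\begin{proof}
We use the packing argument of \cite[Section 5.1]{GKKMW23}, with a list of leaves in place of its randomized decoder. Let $h=\lfloor\frac12\log(1/\delta)\rfloor$, and take the complete binary tree with $2^h$ leaves.

Given the labels, say that an internal node \emph{prefers} its left child if that child is labeled $1$, and its right child otherwise. Let $\Lambda$ be the set of leaves whose root path takes at most $h/25$ non-preferred steps. A leaf is determined by the set of levels at which its path takes such a step. Hence $|\Lambda|\le\sum_{i\le h/25}\binom hi\le2^{h/2}$. In particular, on the empty input some leaf $v$ satisfies $\Pr[v\in\Lambda]\le2^{-h/2}$.

Now place $n$ records at $v$. A step on the path to $v$ is non-preferred only if the left child at that step is mislabeled. That child has weight $0$ or $n$, so this has probability at most $0.01$. By Markov's inequality, $\Pr[v\in\Lambda]\ge3/4$. Group privacy and \eqref{eq:regime} give
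\[
\frac34\le e^{\eps n}\big(2^{-h/2}+\delta/\eps\big)\le3\,\delta^{1/4}e^{\eps n}.
\]
For small $\delta$, this implies $n=\Omega(\log(1/\delta)/\eps)$.
\end{proof}

\end{document}
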